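# Global solutions of two-dimensional capillary water waves in finite depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional irrotational water waves over a flat bottom, with surface tension and without gravity. We prove that small, smooth, localized data give global solutions whose slope and velocity decay at the sharp rate $t^{-1/2}$. No symmetry and no condition on mass or momentum is imposed.

## 1. Introduction

The capillary water wave system governs an irrotational, incompressible fluid that fills the layer $\{x\in\mathbb R,\ -1<y<\eta(t,x)\}$ and is driven by surface tension alone:

$$
\eta_t=G(\eta)\psi,\qquad
\psi_t=\frac{\eta_{xx}}{(1+\eta_x^2)^{3/2}}-\frac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)} .\tag{1.1}
$$

Here $\psi$ is the velocity potential on the surface, and $G(\eta)$ is the Dirichlet–Neumann operator with an impermeable bottom. The depth and the surface tension have been scaled to one. The energy

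$$
\mathcal H=\int\Big(\tfrac12\psi\,G(\eta)\psi+\sqrt{1+\eta_x^2}-1\Big)dx
$$

is conserved. Our main result, Theorem 5.1, is that small localized solutions of (1.1) exist for all time and disperse.

**Infinite depth.** In three dimensions, small global solutions were obtained by Germain, Masmoudi and Shatah [7], Wu [23], and Deng, Ionescu, Pausader and Pusateri [5]. For two-dimensional gravity waves, Wu [22] proved almost global existence, and Ionescu–Pusateri [14] and Alazard–Delort [2] proved global existence. The two-dimensional capillary problem was solved by Ifrim–Tataru [12] and Ionescu–Pusateri [15]. These two-dimensional proofs all use the scaling symmetry.

**Finite depth.** Wang [21] proved global existence in three dimensions, for gravity waves and for capillary waves. In two dimensions, lifespans of order $\varepsilon^{-2}$ are known for gravity waves [8] and for periodic waves with surface tension [4]. When gravity is present there are small solitary waves. Ifrim, Pineau, Tataru and Taylor [11] showed that (1.1) has none. Thus (1.1) is the last of the three classical two-dimensional regimes without solitary waves. To our knowledge, no small data global existence theorem was known in two dimensions and finite depth.

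**The two-dimensional capillary problem.** The bottom creates three difficulties.

First, there is no scaling symmetry. We use the vector field $Z=t(\partial_t+c(x/t)\partial_x)$, where $c(\nu)$ is the phase velocity of the wave with group velocity $\nu$. It does not commute with the linear flow, but a weight in the energy absorbs the commutator.

Second, a wave train drives a mean flow and changes the mean depth [6]. These interactions are resonant, and the usual normal form is singular. We remove the first by adding the potential of the momentum density to the weighted unknown. We remove the second by a gauge transformation built from the potential of the mass density.

Third, long waves are critical: in the region $|x|\lesssim\sqrt t$ we have no decay for $\eta$. We therefore keep the local depth as a parameter in all symbols. The pointwise bound comes from the momentum flux, uniformly down to zero velocity.

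Several tools are borrowed. These are normal forms [19], modified energies [9], the good unknown and the symmetrization of the equations [17, 1], nonlinear weighted unknowns [10], gauge transformations [20], short-time Strichartz estimates [16], and averaging on the wave packet scale [13]. A symmetrized weighted energy identity is used to avoid derivative loss without scaling in [24]. We find the asymptotic modulus of the solution, but we do not study its phase.

Section 2 sets up the calculus, and Section 3 describes the structure of the equations. Section 4 covers the local theory. Section 5 states the theorem and reduces it to four lemmas, which are proved in Sections 6–8. The appendix constructs the modified energy.

## 2. Preliminaries

We write $D=-i\partial_x$, $f^+=f$, $f^-=\bar f$, $\langle f,g\rangle=\operatorname{Re}\int f\bar g$ and $\|f\|=\|f\|_{L^2}$. A function of $\xi$ also denotes its Fourier multiplier, and $\chi=e^{-\xi^2}$. The letter $m$ counts derivatives lost in auxiliary estimates. It may increase finitely many times and is an absolute constant. With $L$ as large as needed, put

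$$
\mathcal M_lf(x)=\sum_{j\le l}\sup_y\langle x-y\rangle^{-L}|\partial^jf(y)|,\qquad \mathcal M=\mathcal M_m .
$$

Then $\|\mathcal M_lf\|_{L^p}\lesssim\|f\|_{W^{l+1,p}}$.

### 2.1. The dispersion relation

For a depth $h$ near $1$, let

$$
\tau_h=\sqrt{\tanh(h\xi)/\xi},\qquad \lambda_h=\xi\tau_h,\qquad \Lambda_h=\xi^2\tau_h .
$$

We omit the index when $h=1$. With $s=\xi/\sinh2\xi$,

$$
\Lambda'=(\tfrac32+s)\lambda,\qquad \xi\lambda'=(\tfrac12+s)\lambda,\qquad \partial_h\Lambda_h|_{h=1}=s\Lambda. \tag{2.1}
$$

Hence $\Lambda''=\tau[(\frac12+s)(\frac32+s)+\xi s']$. For $y=2|\xi|$ we have $\xi s'\ge-y^2/(2\sinh y)\ge-\sqrt6/4$, so $\Lambda''\approx\langle\xi\rangle^{-1/2}$. We will use

$$
\Lambda(\xi_1+\xi_2)-\Lambda(\xi_1)-\Lambda(\xi_2)=\xi_1\xi_2\int_0^1\!\!\int_0^1\Lambda''(a\xi_1+a'\xi_2)\,da\,da'. \tag{2.2}
$$

Let $\kappa(\nu)$ be the inverse function of $\Lambda'$, and define

$$
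c(\nu)=\lambda(\kappa),\qquad \beta(\nu)=\frac{s(\kappa)}{\frac32+s(\kappa)} .
$$

Then $c$ is odd, $\beta$ is even, $c'\approx1$ and $c'(0)=\frac12$. Both $\beta$ and $c-\frac23\nu$ are Schwartz functions. Differentiating $c(\Lambda')=\lambda$ gives

$$
c-\nu+c'\kappa\Lambda''(\kappa)=0. \tag{2.3}
$$

Finally, put

$$
e(\nu,\xi)=\frac{c(\nu)-\lambda(\xi)}{\nu-\Lambda'(\xi)},\qquad \mu_0=e^{-2},\qquad r_0=1-\frac{c'(\nu)}{e}.
$$

Since $e$ is a divided difference of $c$, we have $e\approx1$. Moreover $e-\frac23$ is a symbol of order $-\frac12$, as are its $\langle\nu\rangle\partial_\nu$ derivatives. Also $r_0=O(\nu^2+\xi^2)$, and $(\mu,r)=(\mu_0,r_0)$ solves

$$
(\Lambda'-\nu)\partial_\nu\mu+2r\mu=0. \tag{2.4}
$$

### 2.2. Local expressions

Our unknowns are

$$
v=\psi_x,\qquad h=1+\eta,\qquad \Phi=\eta+i\tau\psi,\qquad U=\Phi_x .
$$

A *local expression* is a smooth map $F(\nu,\Phi)$, defined for $(\eta,U)$ small in $W^{m,\infty}$, which commutes with translations and satisfies, for all $j,n\ge0$ and all $L$,

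$$
\big|(\langle\nu\rangle\partial_\nu)^jd^nF[\dot\Phi_1,\dots,\dot\Phi_n]\big|\lesssim\prod_{i=1}^n\mathcal M(\operatorname{Re}\dot\Phi_i,\partial_x\dot\Phi_i). \tag{2.5}
$$

Along a solution we evaluate $F(x)$ with $\nu=x/t$. In a composition of local expressions, $\nu$ is kept fixed at the output point. Letting it vary instead gives an error with a $\nu$-derivative and a factor $1/t$.

We use two Taylor expansions. In the expansion at $\Phi=0$, the *linear* and *quadratic* parts are denoted by $F_1$ and $F_2$. The expansion at the constant $\Phi(x)$ is

$$
F=f(\nu,h)+\sum_{\iota=\pm}f^\iota(\nu,h,D)U^\iota+\sum_{\iota,\iota'=\pm}f^{\iota\iota'}(\nu,h,D_1,D_2)(U^\iota,U^{\iota'})+O((\mathcal MU)^3), \tag{2.6}
$$

because $\Phi(y)-\Phi(x)=\int_x^yU$. The symbols are Fourier transforms of rapidly decaying distributions of order $m$. They are therefore smooth, with polynomially bounded derivatives. We call the three terms the *frozen*, *first order* and *second order* parts.

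Give weight one to $\nu$, to $U$ and to each frequency, and weight zero to $h$. We say that $F$ has *weight $j$* if its expansion in these quantities starts at weight at least $j$. Equivalently, $F(a\nu,\Phi(a\,\cdot))(0)=O(a^j)$. The *parity* of $F$ is its parity in $a$.

For a plane wave $\Phi=ze^{ikx}$ with $k\ne0$,

$$
F_2=f_+\Phi^2+f_0|\Phi|^2+f_-\bar\Phi^2 .
$$

The middle term is the *mean* of $F$. A statement holds *on shell* if it holds for all such waves with $\nu=\Lambda'(k)$.

Let $Z=t(\partial_t+c(\nu)\partial_x)$. Expanding $tc(y/t)$ at $y=x$ gives

$$
ZF=dF[Z\Phi]+F^\sharp+O(t^{-1}\mathcal MU),\qquad F^\sharp(x)=(c-\nu)\partial_\nu F-c'\,dF[(\cdot-x)U](x). \tag{2.7}
$$

**Lemma 2.1.** (i) If $F$ has weight $j$ and the parity of $j$, then $F^\sharp+\frac j2F$ has weight $j+2$.

(ii) If $F$ has zero mean on shell, so does $F^\sharp$.

*Proof.* The operation $F\mapsto\nu\partial_\nu F+dF[(\cdot-x)U]$ multiplies each monomial by its weight, and $c=\nu/2+O(\nu^3)$. This gives (i). On means, $\sharp$ acts as $(c-\nu)\partial_\nu-c'k\partial_k$. By (2.3), this field is tangent to the curve $\nu=\Lambda'(k)$. ∎

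### 2.3. Local operators

Let $\operatorname{Op}$ be the Weyl quantization. A *local operator of order $d$* is a map

$$
w\mapsto\operatorname{Op}(a)w+\operatorname{Op}(a')\bar w
$$

such that $\langle\xi\rangle^{j-d}\partial_\xi^j(a,a')$ are local expressions, uniformly in $\xi$. The two terms are its *diagonal* and *off-diagonal* parts. *Smoothing* means of every negative order, with $m$ depending on the order.

The standard formulas for products and adjoints preserve this class, since their kernels decay rapidly. Only finitely many seminorms are ever used. The terminology of Section 2.2 applies to the symbols, with $\xi$ of weight one.

## 3. The capillary wave equations

### 3.1. The Dirichlet–Neumann operator

**Lemma 3.1.** There is a local operator $\mathcal Q$, with frozen part $\tau_h^2$, such that $\mathcal Q-\tau^2$ is smoothing and the following holds. If $f$ is smooth, bounded and holomorphic in the fluid, and real on the bottom, then its trace on the surface satisfies $\operatorname{Im}f=\mathcal Q\,\partial_x\operatorname{Re}f$. In particular, $G(\eta)\psi=-q_x$ with $q=\mathcal Qv$.

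*Proof.* Put the bottom on the real axis and reflect. Let $z=x+ih(x)$ and $\Gamma(z)=\frac\pi4/\sinh\frac{\pi z}4$. Cauchy's formula gives

$$
\pi if(x)=\mathrm{p.v.}\!\int\Gamma(z(x)-z(y))z'(y)f(y)\,dy-\int\Gamma(z(x)-\bar z(y))\bar z'(y)\bar f(y)\,dy .
$$

Subtracting the kernels for $\eta=0$, we get

$$
f=-\tanh(2D)f+\operatorname{sech}(2D)\bar f+S(\eta)f .
$$

The pole on the diagonal cancels, so the kernel of $S$ is $C^{m-2}$. It is small, decays exponentially, and depends analytically on $\eta|_{[x,y]}$. For $f=\psi+iq$, the imaginary part reads

$$
q=i\tanh(D)\psi+(1-\tfrac12\operatorname{sech}^2D)\operatorname{Im}S(\eta)(\psi+iq).
$$

We solve this by a Neumann series in an exponentially weighted kernel norm. The result is $q=\tau^2v+S'\psi$, where the kernel of $S'$ has the same regularity and decay. Each term depends on $\eta$ only between consecutive integration points, which gives (2.5). Since $S'1=0$, integration by parts writes $S'\psi$ as an operator of the same kind applied to $v$. The frozen part is found by taking $\eta$ constant. ∎

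### 3.2. Conservation laws

Define

$$
B=\frac{\eta_xv-q_x}{1+\eta_x^2},\quad V=v-B\eta_x,\quad \ell=(1+\eta_x^2)^{-3/2},\quad b_0=\tfrac12(V^2-B^2)+VB\eta_x,
$$

$$
b=b_0-\ell\eta_{xx},\qquad n=1-(1+\eta_x^2)^{-1/2}+\mathcal Qb_0,\qquad p=\eta v,\qquad \Pi=\eta b+n .
$$

The complex velocity has trace $V-iB$. Apply Lemma 3.1 to a primitive of half its square. This gives $(\mathcal Qb_0)_x=\frac12(V^2-B^2)\eta_x-VB=vq_x-\eta_xb_0$. Therefore (compare [3])

$$
\eta_t+q_x=0,\qquad \psi_t+b=0,\qquad n_x=vq_x-\eta_xb,\qquad p_t+\Pi_x=0. \tag{3.1}
$$

The expressions $q,p$ are odd of weight one, and $b,n,\Pi$ are even of weight two. On a plane wave of frequency $k$,

$$
\operatorname{mean}(p,\ b,\ \Pi)=\tfrac12|U|^2\big(\lambda^{-1},\ s,\ \tfrac32+s\big),\qquad n_2=\tfrac12(\tfrac12+s)|U|^2. \tag{3.2}
$$

Here $n_2$ equals its mean by the third identity in (3.1). Thus $\beta\Pi-b$ and

$$
J=\nu p-\Pi
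$$

have zero mean on shell.

### 3.3. The linearized equation

The system is $\Phi_t=P$, where $P=-q_x-i\tau b$ and $P_1=-i\Lambda\Phi$. Put $\mathcal L=dP$. In terms of $\zeta=\dot\eta$ and the good unknown $u=\dot\psi-B\dot\eta$, the equation $\dot\Phi_t=\mathcal L\dot\Phi$ is [17, 1]

$$
\zeta_t+(V\zeta)_x=G(\eta)u,\qquad u_t+Vu_x+(B_t+VB_x)\zeta=(\ell\zeta_x)_x. \tag{3.3}
$$

Hence $\mathcal L=-i\Lambda+i\tau\partial_x(\ell-1)\partial_x\operatorname{Re}$, modulo a local operator of order one.

### 3.4. The weighted unknown

Define

$$
\tilde U=U-i\beta\chi p,\qquad \tilde P=P+i\beta\chi\Pi,\qquad W=t(c\tilde U+\tilde P),
$$

$$
R=i\beta'\chi J,\qquad \mathcal N=\tilde P+\lambda\tilde U=P+i\Lambda\Phi+i\beta\chi(\Pi-\lambda p).
$$

So $W$ is $Z\Phi$ plus a correction, and $\operatorname{Re}W=Z\eta$. The expressions $R$ and $\mathcal N$ have no linear part and have zero mean on shell. By (3.1), $\tilde U_t-\tilde P_x=R/t$. Therefore

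$$
W_t=(Z+1)\tilde P+(c-\nu c')\tilde U+cR,\qquad W_x=(Z+c')\tilde U-R. \tag{3.4}
$$

## 4. Local solutions

We call a local operator $\mathcal A$ of weight two *admissible* if it has three properties.

* For some constant $j$, the operator $\mathcal A-\mathcal L-ij\ell_x\tau\partial_x\operatorname{Re}$ has order zero.
* Its frozen part is $w\mapsto\Lambda_hT\operatorname{Im}w-i\Lambda_hT^{-1}\operatorname{Re}w$. Here $T(\nu,h,\xi)$ is real and even in $\xi$, and $T-1$ is smoothing and vanishes at $h=1$.
* The equation $w_t=\mathcal Aw$ is *reversible*, that is, invariant under $(t,x,\Phi,w)\mapsto(-t,-x,\bar\Phi,\bar w)$.

For example, $\mathcal L$ is admissible with $T=\tau_h/\tau$.

**Lemma 4.1 (Symmetrization).** Let $\mathcal A$ be admissible. There is a local operator $\mathcal G$ of order zero, equal to the identity at $\Phi=0$, such that, with $\nu$ fixed,

$$
(\mathcal G\mathcal A+\mathcal G_t)\mathcal G^{-1}=-i\operatorname{Op}\big(\Lambda_h+(\sqrt\ell-1)\Lambda+V\xi\big)+\mathcal C+\mathcal K. \tag{4.1}
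$$

Here $\mathcal C$ is skew-adjoint, of order $\frac12$, with coefficients $O((\mathcal MU)^2)$. The operator $\mathcal K$ has order zero and weight two, is reversible, and has no frozen part.

*Proof.* Put $\zeta=\operatorname{Re}w$ and $\varpi=\operatorname{Im}w-\tau(B\zeta)$. By (3.3) and Lemma 3.1, modulo order zero,

$$
(\partial_t+V\partial_x)\zeta=\Lambda\varpi,\qquad(\partial_t+V\partial_x)\varpi=(\tau\partial_x\ell\partial_x+j\ell_x\tau\partial_x)\zeta .
$$

Set $\mathcal Gw=\ell^{(\alpha+1)/2}\zeta+i\ell^{\alpha/2}\operatorname{Op}(T)\varpi$. The two operators on the right acquire the symbols

$$
\sqrt\ell\,\Lambda+id_1\ell^{-1/2}\ell_x\lambda\quad\text{and}\quad-\sqrt\ell\,\Lambda-id_2\ell^{-1/2}\ell_x\lambda,
$$

where $d_1=\frac34(\alpha+\frac12)$ and $d_2=d_1+\frac14-j$. For $\alpha=\frac23(j-1)$ we have $d_2=-d_1$, so the subprincipal terms form a skew-adjoint operator. The factor $T$ turns the frozen part into $-i\Lambda_h$. The change of unknown preserves weight and reversibility. ∎

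**Theorem 4.2 (Local solutions).** Schwartz data give a unique solution of (1.1) in $C([0,T^*);H^\infty)$. It continues while $(\eta,v)$ is bounded in $W^{3,\infty}$ and $h$ is bounded below. While $(\eta,U)$ is small in $W^{m,\infty}$, the functions $xU$ and $x\eta$ are continuous in time with values in $H^\infty$.

*Proof.* The first two statements are [1, Theorem 1.1] and [18, Theorem 1.3]. Those papers include a gravity term $g\eta$, which is of lower order in the presence of surface tension and plays no role.

For the last statement, let $x_a=a\tanh(x/a)$. The function $w=x_aU$ solves $w_t=\mathcal Lw-[\mathcal L,x_a]U$. The source is bounded in every $H^j$, uniformly in $a\ge1$. The derivative $\partial^jw$ solves an admissible equation, up to this source and terms bounded by $\|w\|_{H^j}$. Lemma 4.1 and Gronwall's inequality bound $\|w\|_{H^j}$ uniformly. Now let $a\to\infty$, and use $x\eta_t=-xq_x$. ∎

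## 5. Global solutions for small localized data

**Theorem 5.1.** There are an integer $N$ and $\varepsilon_*>0$ with the following property. Let $\eta_0,\psi_0$ be real Schwartz functions, put $U_0=\partial_x(\eta_0+i\tau\psi_0)$, and assume

$$
\varepsilon_0:=\|U_0\|_{H^N}+\|xU_0\|+\|\langle x\rangle\eta_0\|\le\varepsilon_* .
$$

Then (1.1) has a unique solution in $C(\mathbb R;H^\infty)$ with these data, and

$$
\langle t\rangle^{-1/100}\|U\|_{H^N}+\langle t\rangle^{1/2}\|(\eta_x,\psi_x)\|_{W^{10,\infty}}+\big\|(1+|x|\langle t\rangle^{-1/2})\eta\big\|_{L^\infty}\lesssim\varepsilon_0. \tag{5.1}
$$

For every $\nu\ne0$ the limit $A(\nu)=\lim_{t\to+\infty}t|U(t,\nu t)|^2$ exists, and $\int A\,d\nu=2\mathcal H$. In particular, the rate $t^{-1/2}$ is sharp for every nonzero solution.

Fix $\delta=1/100$, and choose constants in the order

$$
m\ll K\ll\sigma^{-1}\ll N\ll T_0\ll\varepsilon^{-1},
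$$

with $K$ and $N$ multiples of $4$. Implicit constants do not depend on $T_0$ or $\varepsilon$. We translate time so that the data are given at $t=T_0$, and set

$$
\varepsilon=T_0^2\varepsilon_0,\qquad \varepsilon'=\varepsilon(\varepsilon^{1/2}+T_0^{-\delta/4}).
$$

**Proposition 5.2 (Bootstrap).** Suppose that, on $[T_0,T_1]$,

$$
\|U\|_{H^N}+\|W\|\le\varepsilon t^\delta,\qquad \|U\|_{W^{K,\infty}}+\|\nu\eta\|_{L^\infty}\le\varepsilon t^{-1/2}. \tag{5.2}
$$

Then (5.2) holds with $\varepsilon/2$ in place of $\varepsilon$.

The distance of the solution from the shell is measured by

$$
\Xi=\langle\nu\rangle^{-1}(c(\nu)-\lambda(D))U,\qquad \rho(t)=\varepsilon t^{-1}+\|\Xi\|_{W^{K/2,\infty}} .
$$

From now on we assume (5.2).

**Lemma 5.3 (Averaged dispersion).** $\int_{T_0}^t\rho(t')\,t'^{\,2\delta}dt'\lesssim\varepsilon t^{2\delta}$.

**Lemma 5.4 (Sobolev energy estimate).** $\|U\|_{H^N}\lesssim\varepsilon't^\delta$.

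**Lemma 5.5 (Weighted energy estimate).** $\|W\|\lesssim\varepsilon't^\delta$.

**Lemma 5.6 (Pointwise decay).** $\|U\|_{W^{K,\infty}}+\|\nu\eta\|_{L^\infty}\lesssim\varepsilon't^{-1/2}$.

Lemmas 5.4–5.6 give Proposition 5.2, since $\varepsilon'\ll\varepsilon$. The second bound in (5.2) implies $|\eta|\lesssim\varepsilon(1+|x|/\sqrt t)^{-1}$. Theorem 4.2, continuity and reversibility then give global existence and (5.1). The statement about $A$ is proved in Section 8.4.

## 6. Dispersive estimates

By Lemma 3.1, $\mathcal H\approx\|U\|^2$, so $\|U\|\lesssim\varepsilon_0$. Interpolation gives $\|U\|_{W^{N/2,\infty}}\lesssim\varepsilon$, and the definition of $W$ gives $\|\langle\nu\rangle^{-1}W\|_{H^{N/4}}\lesssim\varepsilon t^{1+\delta}$. Interpolating again, with $N_1=\lfloor\delta N/4\rfloor$,

$$
\|U\|_{H^{N/2}}\lesssim\varepsilon t^{\delta/2},\qquad\|U\|_{W^{N_1,\infty}}\lesssim\varepsilon t^{-1/2+\delta/2},\qquad\|\langle\nu\rangle^{-1}W\|_{H^{N_1}}\lesssim\varepsilon t^{2\delta}. \tag{6.1}
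$$

### 6.1. Localization near the shell

**Lemma 6.1.**

(a) If $f(\nu,\xi)$ is a symbol as in (2.6) that vanishes at $\xi=\kappa(\nu)$, then $|f(\nu,D)U|\lesssim\mathcal M\Xi+t^{-1}\mathcal MU$.

(b) $|\eta|\,\mathcal M_lU_x\lesssim\varepsilon t^{-1/2}\mathcal M_{l+1}U+\varepsilon\mathcal M_{l+1}\Xi$.

(c) $\|\Xi\|_{W^{2K,\infty}}\lesssim\varepsilon t^{-1+2\delta}$, $\ \|\Xi\|_{H^{2K}}\lesssim\varepsilon t^{-1/2+\delta}$, and $\rho\lesssim t^{-1}\big(\varepsilon+\|\langle\nu\rangle^{-1}W\|_{W^{K/2,\infty}}\big)$.

(d) If $F$ has weight two and no frozen or linear part, then $\|F\|_{L^\infty}\lesssim\varepsilon\rho$ and $\|F\|_{H^K}\lesssim\varepsilon^2t^{-1/2+\delta}$.

*Proof.* For (a), divide $f$ by $\langle\nu\rangle^{-1}(c-\lambda)$. Do this directly where $\langle\nu\rangle\gg\langle\xi\rangle$, and by Taylor's formula elsewhere. For (b), write $U_x=i\tau^{-1}(cU-\langle\nu\rangle\Xi)$ and use $|\nu\eta|\le\varepsilon t^{-1/2}$.

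For (c), the definition of $W$ gives

$$
(c-\lambda)U=W/t-H,\qquad H=P+i\Lambda\Phi+i\beta\chi(\Pi-cp). \tag{6.2}
$$

The first order symbols of $H$ are smoothing. They vanish at $h=1$ and at $\nu=\xi=0$. So (2.6) and (b) give

$$
|\partial^lH|\lesssim\varepsilon\mathcal M_1\Xi+(\varepsilon t^{-1/2}+\mathcal M_{l+m}U)\,\mathcal M_{l+m}U .
$$

We absorb the first term and use (5.2) and (6.1). For (d), the same expansion gives $|F|\lesssim\varepsilon\mathcal M\Xi+\varepsilon t^{-1/2}\mathcal MU$, and similarly for derivatives. ∎

### 6.2. The equation for $W$

A local expression sees a variation $\dot\Phi$ only through $\dot\eta=\operatorname{Re}\dot\Phi$ and $\dot v=\tau^{-1}\operatorname{Im}\dot\Phi_x$. Define the variation $\mathcal Tw=(\dot\eta,\dot v)$ by

$$
\dot\eta=\operatorname{Re}w,\qquad(\tau-\beta\chi\eta)\dot v=\operatorname{Im}w_x+\beta\chi(v\operatorname{Re}w),
$$

so that $d\tilde U[\mathcal Tw]=w_x$. The operator on the left is inverted by a Neumann series. Up to smoothing terms, $\mathcal Tw$ is the variation $w$ itself.

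By (2.7) and the second identity in (3.4), $Z\Phi$ equals $\mathcal TW+(0,v_*)$, up to errors with a factor $1/t$, where

$$
v_*=(\tau-\beta\chi\eta)^{-1}\operatorname{Im}(R-c'\tilde U-\tilde U^\sharp).
$$

By Lemma 2.1, $v_*$ has weight three. It has no frozen or linear part. Therefore, for every local expression $F$,

$$
ZF=dF\,\mathcal TW+F^\flat+\mathcal E,\qquad F^\flat=F^\sharp+dF[(0,v_*)], \tag{6.3}
$$

$$
\|\mathcal E\|_{H^K}\lesssim\varepsilon t^{-1+\delta/2}+\varepsilon^2t^{-1+\delta}. \tag{6.4}
$$

No derivative of $W$ is lost here, because every error containing $W$ also contains $\chi$ and a small factor. If $F_1=0$, the first term in (6.4) can be dropped. Lemma 2.1(i) holds for $\flat$, and so does (ii) when $F_1=0$.

**Lemma 6.2.** The operator $\mathcal A=d\tilde P\,\mathcal T$ is admissible, with $T=\tau_h/(\tau-\beta\eta\chi)$, and

$$
W_t=\mathcal AW+t^{-1}\operatorname{Op}(r_0)W+\mathcal F+\mathcal E, \tag{6.5}
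$$

where $\mathcal E$ satisfies (6.4). The local expression $\mathcal F$ has weight four, no frozen or linear part, smoothing first order symbols, and zero mean on shell.

*Proof.* The difference $\mathcal A-\mathcal L$ is smoothing, and all definitions are reversible. At $U=0$ we have $db=-\dot\eta_{xx}$ and $d\Pi=-\eta\dot\eta_{xx}$, which gives $T$.

By construction, $\tilde U^\flat=R-c'\tilde U$. From (2.7), $(\lambda\tilde U)^\flat=\lambda\tilde U^\flat-c'D\lambda'\tilde U$. Insert $\tilde P=\mathcal N-\lambda\tilde U$ into (3.4) to get

$$
W_t=\mathcal AW+\big[c-\lambda-c'(\nu-\Lambda')\big]\tilde U+\mathcal N+\mathcal N^\flat+(c-\lambda)R+\mathcal E .
$$

The bracket equals $r_0(c-\lambda)$, and $(c-\lambda)\tilde U=W/t-\mathcal N$. This gives (6.5) with

$$
\mathcal F=\mathcal N+\mathcal N^\flat-r_0\mathcal N+(c-\lambda)R .
$$

The weight and the mean follow from Lemma 2.1. Each first order symbol contains $\chi$ or $\tau_h^2-\tau^2$, or a derivative of one of them. ∎

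### 6.3. Proof of Lemma 5.3

Van der Corput's lemma and the $TT^*$ argument give

$$
\|e^{-it\Lambda_h}f\|_{L^4_tL^\infty_x}\lesssim\|f\|_{H^1},
$$

uniformly for constant $h$ near $1$.

Let $I=[t_1,t_1+t_1^{1/4}]$. Take a smooth partition of unity $\varphi_j$ of $\mathbb R$ at scale $t_1^{1/4}$, with centers $x_j$, and put $W_j=\langle x_j/t_1\rangle^{-1}\varphi_jW$. On each box, $h$ varies by $O(t_1^{-1/4})$. By (6.5), (6.1) and Lemma 6.1(d),

$$
\partial_tW_j=\mathcal A_jW_j+f_j,\qquad\Big(\sum_j\|f_j\|_{H^{K/2+1}}^2\Big)^{1/2}\lesssim\varepsilon t_1^{-1/4+2\delta}.
$$

Here $\mathcal A_j$ is the frozen part of $\mathcal A$ at $(t_1,x_j)$. It has constant coefficients and is conjugate to some $-i\Lambda_h$ by a bounded multiplier. Summing the Strichartz estimates in $\ell^2$, we obtain

$$
\|\langle\nu\rangle^{-1}W\|_{L^4(I;W^{K/2,\infty})}\lesssim\varepsilon t_1^{2\delta}.
$$

So the average of $\|\langle\nu\rangle^{-1}W\|_{W^{K/2,\infty}}$ over $I$ is $O(\varepsilon t_1^{2\delta-1/16})$. Since $2\delta<1/16$, Lemma 6.1(c) finishes the proof. ∎

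### 6.4. Long waves

Let $\mathcal D$ be the class of $f$ such that

$$
|\langle f,\phi\rangle|\lesssim\varepsilon t^\delta\big(t^{-1/2}\|\phi\|+\|\phi_x\|_{H^m}\big).
$$

It contains $W_x$, $U_x$, and every function of size $\varepsilon t^{-1/2+\delta}$ in $H^{-m}$. Local operators preserve it, because their commutators with $\partial_x$ have size $t^{-1/2}$. By (6.2), $\nu U\in\mathcal D$, and hence $\nu q\in\mathcal D$. By (2.6), $\mathcal D$ contains every local expression of weight two without frozen part. It also contains $dF\,\mathcal TW$ for $F=p,q$, since the frozen symbol of $dF\,\mathcal T$ vanishes at $\xi=0$.

**Lemma 6.3.** Let $X=\int_{-\infty}^x\eta$ and $Y=ZX-c'X$. Then

$$
\|\langle\nu\rangle^{-1}Y\|\lesssim\varepsilon t^{1/2+\delta},
$$

$$
\|\nu\langle\nu\rangle^{-2}(c\eta-q)\|+\|Y_x-\operatorname{Re}W\|+\|Y_t+dq\,\mathcal TW\|\lesssim\varepsilon t^{-1/2+\delta}, \tag{6.6}
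$$

$$
\|x\eta\|_{L^\infty}\lesssim\varepsilon t^{1/4+\delta}+t^{1/2}\sup_{T_0\le t'\le t}t'^{\,1/2}\|q(t')\|_{L^\infty}. \tag{6.7}
$$

*Proof.* Put $\theta=\nu/c$ and $Y_0=x\eta-t\theta q-X$. Then

$$
\partial_xY_0=\theta\operatorname{Re}W-\theta'q,\qquad\partial_tY_0=-\theta Zq+(1-\theta^2c')q .
$$

Since $\theta(0)=2$, the expression $-\theta q^\flat+(1-\theta^2c')q$ has weight three. So $\partial_tY_0\in\mathcal D$.

Write $[f]=f(t)-f(T_0)$. Estimate frequencies below $t^{-1/2}$ by integrating in time, and the others by the $x$-derivative. This gives

$$
\|[Y_0]\|\lesssim\varepsilon t^{1/2+\delta},\qquad\|[Y_0]\|_{L^\infty}\lesssim\varepsilon t^{1/4+\delta}.
$$

Now $[x\eta]=[Y_0]+[t\theta q]-\int_{T_0}^tq$. This proves (6.7), and also $\|x\eta\|+\|[X]\|\lesssim\varepsilon t^{1+\delta}$. Since $\partial_t(xX)=-t\nu q\in t\mathcal D$, the same frequency splitting gives $\|x[X]\|\lesssim\varepsilon t^{3/2+\delta}$. As $|X(T_0)|\lesssim\varepsilon_0$, we obtain

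$$
\|\langle\nu\rangle^{-1}Y_0\|+\|\nu\langle\nu\rangle^{-2}X\|\lesssim\varepsilon t^{1/2+\delta}.
$$

The functions $c''$ and $1-\theta c'$ are Schwartz and vanish at $0$. The bounds on $Y$, $c\eta-q$ and $Y_x$ therefore follow from

$$
\theta Y=Y_0+(1-\theta c')X,\qquad t(c\eta-q)=Y+c'X,\qquad Y_x=\operatorname{Re}W-t^{-1}c''X .
$$

Finally,

$$
Y_t=-Zq+c'(1-\theta)q+(1-\theta c')(c\eta-q)+t^{-1}\nu c''X .
$$

The expression $c'(1-\theta)q-q^\flat$ has weight three. Its linear part is $c'\operatorname{Re}(\Lambda'-\theta\lambda)\Phi$, which vanishes on shell. Lemma 6.1 and (6.3) complete the proof of (6.6). ∎

## 7. Energy estimates

### 7.1. The linear estimate

Let $\mathcal A$ be admissible, and consider the part of $\mathcal Aw$ that is linear in $\Phi$. Denote by $a^{\iota\iota'}(k,\xi)$ the coefficient of $\widehat{\Phi^\iota}(k)\widehat{w^{\iota'}}(\xi)$ in it, evaluated at $\nu=\iota\Lambda'(k)$. The phases are

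$$
\Omega^{\iota\iota'}=\Lambda(k+\xi)-\iota\Lambda(k)-\iota'\Lambda(\xi).
$$

By (2.2), for $k\ne0$ they vanish in only two cases: $\xi=0$ with $\iota=+$, and $k+\xi=0$ with $\iota'=-\iota$.

**Proposition 7.1.** Let $\mu(\nu,\xi)$ and $r(\nu,\xi)$ be real symbols satisfying (2.4), with $r$ of order zero and $\mu$ constant modulo order $-\frac12$. Put $\tilde a^{\iota\iota'}=\mu(\iota\Lambda'(k),k+\xi)\,a^{\iota\iota'}$, and assume:

(R1) $\tilde a^{\iota\iota'}=0$ wherever $\Omega^{\iota\iota'}=0$ and $k\ne0$.

(R2) The Taylor polynomial of degree three of $\tilde a^{--}$ at the origin is divisible by $k^2+k\xi+\xi^2$.

Then there is a quadratic form $E(t)$ with $|E-\langle\operatorname{Op}(\mu)w,w\rangle|\lesssim\varepsilon\|w\|^2$ such that solutions of $w_t=\mathcal Aw+t^{-1}\operatorname{Op}(r)w+f$ satisfy

$$
|E'|\lesssim(\rho+t^{-2})\|w\|^2+\|f\|\|w\| .
$$

The proof is in the appendix.

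### 7.2. Proof of Lemma 5.4

Let $w=(1+\partial^N)U$, so that $w_t=\mathcal LU+\partial^{N+1}P$. Fix $l_0$ with $m\ll l_0\ll K$. By the chain rule,

$$
\partial^{N+1}P=\sum_{l\le l_0}\binom{N+1}{l}(\operatorname{ad}_\partial^l\mathcal L)\,\partial^{N-l}U+\sum C\,d^nP[\partial^{j_1}U,\dots,\partial^{j_n}U],
$$

where the second sum has $n\ge2$, $\sum j_i=N+1-n$ and $j_i<N-l_0$.

By Section 3.3, the terms with $1\le l\le l_0$ equal $i(N+1)\ell_x\tau\partial_x\operatorname{Re}w$, plus an operator of order zero without frozen part applied to $w$.

The terms with $n\ge3$ are $O(\varepsilon^2t^{-1}\|w\|)$ in $L^2$. This follows from (2.5) and the Gagliardo–Nirenberg inequality between $W^{K,\infty}$ and $H^N$, because $\sum(j_i+m+2-K)_+\le N-K$.

With the same error, we evaluate $d^2P$ at the constant $\Phi(x)$. This gives a bilinear multiplier. Split it smoothly and label the frequencies so that $\langle k\rangle\le2\langle\xi\rangle$. After division by $1+\xi^N$, its symbol and all its derivatives are $O(\langle k\rangle^{l_0}\langle\xi\rangle^{m-l_0})$. So it is an operator of order zero applied to $w$, to as many seminorms as we need.

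One more rearrangement is needed. In the first order part, take a smooth piece containing all terms where $w$ has frequency $|\xi|\le1$ and $U$ has frequency $|k|\ge10$. There we exchange the roles of the two factors by

$$
\hat U(k)\hat w(\xi)=\frac{1+\xi^N}{1+k^N}\hat U(\xi)\hat w(k).
$$

We have obtained $w_t=\mathcal A_Nw+f$, with $\mathcal A_N$ admissible and $\|f\|\lesssim\rho\|w\|$. Moreover $a^{\iota\iota'}(k,0)=0$ for $|k|\ge10$. Take $r=0$ and $\mu=\mu(\xi)\ge0$, equal to $0$ for $|\xi|\le10$ and to $1$ for $|\xi|\ge20$. Then (R1) and (R2) hold. Proposition 7.1, Lemma 5.3 and $\|U\|\lesssim\varepsilon_0$ give

$$
\|w\|^2\lesssim(\varepsilon+T_0^{-1})\varepsilon^2t^{2\delta}. \qquad ∎
$$

### 7.3. The source terms

**Lemma 7.2.** Let $F$ have weight four, no frozen or linear part, and smoothing first order symbols. If $F_2$ vanishes on shell, then $\|F\|\lesssim\varepsilon\rho t^\delta$.

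*Proof.* With $h$ fixed at the output point, put $U_h=\eta_x+i\tau_hv$. The first order part of $F$ is a sum of terms $\eta f(\nu,h,D)U_h$ and their conjugates, where $f$ is smoothing and has weight three. Divide:

$$
f=g_0(\nu,h)+g_1(\nu,h,\xi)\,(c-\lambda_h(\xi)).
$$

Here $g_0=O(\nu^3)$ decays rapidly. The symbol $g_1$ has order zero and weight two, and is $O(\langle\nu\rangle^{-1})$.

With $T$ as in Lemma 6.2, the first order part of $t^{-1}(\operatorname{Re}W+iT\operatorname{Im}W)$ is

$$
c\eta_x-\tau_h^2v_x+i\tau_h(cv+\eta_{xx})=(c-\lambda_h)U_h .
$$

Hence the local expression

$$
t^{-1}\eta\,g_1(\nu,h,D)(\operatorname{Re}W+iT\operatorname{Im}W)+c^{-1}g_0\,(c\eta-q)\,U_h
$$

has first order part $\eta fU_h$. It has weight four, and its quadratic part vanishes on shell. Its norm is $O(\varepsilon^2t^{-1+\delta})$ by (5.2) and (6.6). After subtracting such terms, we may assume that $F$ has no first order part.

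The second order symbols of $F$ vanish at the origin. By Lemma 6.1(b), we may set $h=1$ in them at the cost of $O(\varepsilon\rho\,\mathcal MU)$. What remains is $F_2$. Its symbols vanish when both frequencies are on shell. Dividing as in Lemma 6.1(a) gives $|F_2|\lesssim\rho\,\mathcal MU$. ∎

### 7.4. Proof of Lemma 5.5

**1. The gauge.** Let $\gamma$ solve $\gamma=\beta\chi(Y+\eta\gamma)$, and put $\tilde W=W+\gamma\tilde U$. By Lemma 6.3,

$$
\|\gamma\|_{H^m}\lesssim\varepsilon t^{1/2+\delta},\qquad\|\tilde W-W\|\lesssim\varepsilon^2t^\delta .
$$

Since $\mathcal T\tilde U=U$ when $\nu$ is fixed, we have $\tilde U_t=\mathcal A\tilde U$ and $q_x=dq\,\mathcal T\tilde U$, up to $O(t^{-1}\mathcal MU)$. So (6.6) gives, up to $O(\varepsilon t^{-1/2+\delta})$ in $H^m$,

$$
(1-\beta\chi\eta)\gamma_x=\beta\chi\operatorname{Re}\tilde W,\qquad(1-\beta\chi\eta)\gamma_t=\beta\chi\big(-dq\,\mathcal T\tilde W+[dq\,\mathcal T,\gamma]\tilde U\big). \tag{7.1}
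$$

Commutators with $\gamma$ depend only on $\gamma_x$. Hence (7.1) expresses $\gamma_x$ and $\gamma_t$ as smoothing local operators applied to $\tilde W$, of weights zero and one.

In the equation for $\tilde W$, the new terms are $\gamma_t\tilde U-[\mathcal A,\gamma]\tilde U$. They have weight two and carry a factor $U$. Substituting (7.1), we get

$$
\tilde W_t=\tilde{\mathcal A}\tilde W+t^{-1}\operatorname{Op}(r_0)\tilde W+\mathcal F+\mathcal E,
$$

where $\tilde{\mathcal A}$ is admissible and $\|\mathcal E\|$ obeys the bound (6.4).

**2. The resonance conditions.** We have $\mathcal A=-i\Lambda+d\mathcal N\,\mathcal T$. So the symbol of $\tilde{\mathcal A}$ splits as $a=a_{\mathcal L}+a_\beta+a_\gamma$. The three terms come from $\mathcal L$, from $i\beta\chi(\Pi-\lambda p)$, and from the gauge. Let $p^{\iota\iota'}$ be the symbol of $dp$. The identity $p_t+\Pi_x=0$ and (7.1) give

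$$
a_\beta^{\iota\iota'}=-i\beta\chi(k+\xi)\frac{\Omega^{\iota\iota'}}{k+\xi}\,p^{\iota\iota'},\qquad a_\gamma^{+\iota'}=\frac i2\beta\chi(\xi)\,k\,\frac{\Omega^{+\iota'}}{\xi},\qquad a_\gamma^{-\iota'}=0 .
$$

*The case $k+\xi=0$, $\iota'=-\iota$.* Here $a_\gamma=0$. The sum $a_{\mathcal L}+a_\beta$ is the coefficient of the mean of $\mathcal N$ on shell, which is zero.

*The case $\xi=0$, $\iota=+$.* Here $a_\beta=0$. A constant variation only changes the depth, so $a_{\mathcal L}=-\frac i2\partial_h\Lambda_h=-\frac i2s\Lambda(k)$. By (2.1), $a_\gamma=\frac i2\beta k\Lambda'(k)=\frac i2s\Lambda(k)$. This proves (R1).

*The origin.* The symbol $p^{--}=-\frac14(k/\tau(k)+\xi/\tau(\xi))$ is divisible by $k+\xi$. Thus $a_\beta^{--}$ is a smooth multiple of $\Omega^{--}=2(k^2+k\xi+\xi^2)+O(k^4+\xi^4)$. The symbol $a_{\mathcal L}^{--}$ is even. The weight two part of $P_2$ is $-(\eta v)_x-\frac i2v^2$, so the leading term of $a_{\mathcal L}^{--}$ is

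$$
\tfrac i4\big((k+\xi)^2-k\xi\big)=\tfrac i4(k^2+k\xi+\xi^2).
$$

This proves (R2).

**3. The source.** On shell, $\mathcal F_2=f_+(k)\Phi^2+f_-(k)\bar\Phi^2$ with $f_\pm=O(k^4)$. The phases $\Lambda(2k)\mp2\Lambda(k)$ vanish only at $k=0$, and exactly to second order. Hence there is $Q=\sum_\iota U^\iota g_\iota(D)U^\iota$, with smooth symbols of polynomial growth, such that

$$
\mathcal F-(\partial_t-\tilde{\mathcal A})Q
$$

satisfies the hypotheses of Lemma 7.2. Also $\|Q\|\lesssim\varepsilon^2t^{-1/2+\delta}$.

Apply Proposition 7.1 to $w=\tilde W-Q$, with $(\mu,r)=(\mu_0,r_0)$. We have $E\approx\|w\|^2$, since $T_0$ is large, and $\|f\|\lesssim\varepsilon\rho t^\delta+\varepsilon t^{-1+\delta/2}$. Lemma 5.3 gives

$$
\|W\|^2\lesssim(\varepsilon+T_0^{-\delta/2})\varepsilon^2t^{2\delta}. \qquad ∎
$$

## 8. Pointwise estimates

In this section the exponents $C$ depend only on $K$. We choose $\sigma$ so that $C\sigma\le1/10$ for all of them and $3/(4\sigma)$ is an integer.

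### 8.1. Large velocities

Let $\varrho=\min(\langle\nu\rangle,t^\sigma)$. By (6.2),

$$
\varrho^j|\partial^lU|\lesssim t^{j\sigma-1}\langle\nu\rangle^{-1}|\partial^lW|+\varrho^{j-1}\mathcal M_{l+m}U .
$$

Iterate from $j=3/(4\sigma)$ down to $0$ and use (6.1). This gives

$$
\|\mathcal M_KU\|_{(L^2\cap L^\infty)(|\nu|\ge t^\sigma)}\lesssim\varepsilon t^{-3/4+\delta}. \tag{8.1}
$$

### 8.2. Transport along rays

Put

$$
\Theta=t(cp-\Pi),\qquad \Theta^*=\Theta-\eta\,g(D)\operatorname{Im}W,\qquad g=(\tfrac32-s)/\tau .
$$

Fix $\nu_0$. Let $\phi=t^{-1/2}\phi_0((x-\nu_0t)/\sqrt t)$, where $\phi_0\in C_c^\infty(-1,1)$ has integral one.

**Lemma 8.1.** $\big|\frac d{dt}\int\Theta^*\phi\,dx\big|\lesssim\varepsilon^2\langle\nu_0\rangle^Ct^{-6/5}$.

*Proof.* We suppress powers of $\langle\nu_0\rangle$. Note that $\|\partial^j\phi\|\lesssim t^{-1/4-j/2}$ and $\rho\lesssim\varepsilon t^{-1+2\delta}$. By (3.1),

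$$
\Theta_x=(Z+c')p,\qquad(\partial_t+\nu\partial_x)\Theta=(Z+1)J .
$$

Also

$$
\frac d{dt}\int\Theta^*\phi=\int\phi\,(\partial_t+\nu\partial_x)\Theta^*-\frac12\int(\nu-\nu_0)\phi\,\Theta^*_x .
$$

By (6.3) and Lemma 6.1(d),

$$
\Theta_x=dp\,\mathcal TW+O_{L^2}(\varepsilon^2t^{-1/2+\delta}). \tag{8.2}
$$

So $\Theta_x^*\in\varepsilon\mathcal D$, and the second integral is $O(\varepsilon^2t^{-5/4+\delta})$.

For the first integral we use (6.3) and (6.5). Up to $O(\varepsilon^2t^{-1+\delta})$ in $H^{-m}$,

$$
(\partial_t+\nu\partial_x)\Theta^*=\mathcal BW+(J+J^\flat)-\eta g\operatorname{Im}\mathcal F,
$$

$$
\mathcal Bw=dJ\,\mathcal Tw-\eta_t\,g\operatorname{Im}w-\eta g\operatorname{Im}\mathcal Aw-\nu\partial_x(\eta g\operatorname{Im}w).
$$

Lemma 7.2 applies to $\eta g\operatorname{Im}\mathcal F$. The expression $J+J^\flat$ has weight four and zero mean on shell. As in Section 7.4, there is a bilinear $Q$ of size $\varepsilon^2/t$ such that Lemma 7.2 applies to $\langle\nu\rangle^{-1}\chi(J+J^\flat)-Q_x$. Since $\|(1-\chi)\phi\|\lesssim t^{-5/4}$, these terms contribute $O(\varepsilon^2t^{-5/4+3\delta})$.

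It remains to bound $\langle W,\mathcal B^*\phi\rangle$. The operator $\mathcal B$ has weight two and vanishes at $\Phi=0$. Taylor expansion of $\phi$ gives

$$
\mathcal B^*\phi=S\phi+S'\phi_x+O_{L^2}(\varepsilon t^{-5/4}),\qquad S=\mathcal B^*1 .
$$

The expression $S'$ has weight one and vanishes at $\Phi=0$. So $|S'|\lesssim|\nu\eta|+\mathcal MU\lesssim\varepsilon t^{-1/2}$. The expression $S$ has weight two. It has no frozen part, because at $U=0$ the operator $\mathcal B$ involves only $w_x$.

To find $S_1$, use $\int p=\frac12\langle\Phi,D\tau^{-1}\Phi\rangle$ and

$$
\int\Pi_2=\tfrac32\|\eta_x\|^2+\langle\tau v,s\tau v\rangle=\tfrac12\langle U,(\tfrac32+s)U\rangle+\tfrac12\langle U,(\tfrac32-s)\bar U\rangle .
$$

With $\nu$ fixed, these give

$$
\int dJ_2[w]=\big\langle w,\ D\tau^{-1}(\nu-\Lambda')\Phi-g\Lambda\bar\Phi\big\rangle .
$$

The other terms of $\mathcal B$ contribute $\langle w,g\Lambda\bar\Phi\rangle$. Hence $S_1=-i\tau^{-1}(\nu-\Lambda')U$, which vanishes on shell. By Lemma 6.1, $|S|\lesssim\rho$. Therefore $\|\mathcal B^*\phi\|\lesssim\varepsilon t^{-5/4+2\delta}$, and the lemma follows. ∎

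### 8.3. Proof of Lemma 5.6

Put $\omega=Z\psi=t(cv-b)$. By (3.1),

$$
\Theta=\eta\omega-tn,\qquad(tn)_x=\eta_x\omega-v\operatorname{Re}W. \tag{8.3}
$$

The definition of $W$ gives

$$
(\tau-\beta\chi\eta)\omega=\operatorname{Im}W-\beta\chi(tn)+O(\mathcal MU).
$$

Since $|tn|\lesssim\varepsilon^2$ and $\beta$ is Schwartz, we can write $\omega=\omega'+\omega''$ with

$$
\|\langle\nu\rangle^{-1}\omega'\|_{H^1}\lesssim\varepsilon t^{2\delta},\qquad|\omega''|\lesssim\varepsilon^2\langle\nu\rangle^{-L}.
$$

Integrating (8.3) over $I_t=\{|x-\nu_0t|\le\sqrt t\}$, we get

$$
\Big|tn(t,\nu_0t)+\int\Theta^*\phi\Big|\lesssim\varepsilon^3\langle\nu_0\rangle^{-L}+\varepsilon^2\langle\nu_0\rangle^Ct^{-1/5}.
$$

Let $t_0=\max(T_0,|\nu_0|^{1/\sigma})$. At $t=t_0$ we have $|tn|\lesssim\varepsilon^2t_0^{-1/5}$ on the ray, by the size of the data or by (8.1). Lemma 8.1 then gives, for $t\ge t_0$,

$$
|tn(t,\nu_0t)|\lesssim\varepsilon^3\langle\nu_0\rangle^{-L}+\varepsilon^2\langle\nu_0\rangle^Ct_0^{-1/5}. \tag{8.4}
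$$

By Lemma 6.1(a) and (c), for $l\le K$,

$$
|(\partial_x-i\kappa(\nu))\partial^lU|\lesssim\varepsilon\langle\nu\rangle^Ct^{-1+2\delta}. \tag{8.5}
$$

So near each point, $U$ is a plane wave up to this error. Since $|n-n_2|\lesssim(|\eta|+\mathcal MU)(\mathcal MU)^2$, formula (3.2) gives

$$
tn=\tfrac12\big(\tfrac12+s(\kappa)\big)t|U|^2+O\big(\varepsilon^2|\eta|+\varepsilon^2\langle\nu\rangle^Ct^{-1/5}\big). \tag{8.6}
$$

The coefficient is at least $\frac14$, and $|\eta|\lesssim\varepsilon\langle\nu\rangle^{-L}+\varepsilon t^{-1/2}$. Combining (8.4)–(8.6) with $|\kappa|\lesssim\langle\nu\rangle^2$ and $\langle\nu_0\rangle\lesssim t_0^\sigma$, we find

$$
t\langle\nu\rangle^2|\partial^lU|^2\lesssim\varepsilon^3+\varepsilon^2T_0^{-1/10}\qquad(l\le K,\ |\nu|\le t^\sigma). \tag{8.7}
$$

Together with (8.1), this is the bound on $U$. The bound on $\nu\eta$ now follows from (6.7). ∎

### 8.4. The limiting profile

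Fix $\nu_0\ne0$. On $I_t$ we have $|\eta|\lesssim t^{-1/2}$ for large $t$. By (8.2), $\|\Theta_x\|_{L^2(I_t)}\lesssim t^{-1/2+2\delta}$. So the oscillation of $\Theta$ on $I_t$ tends to zero. The terms $\eta\omega$ and $\Theta-\Theta^*$ also tend to zero there.

By Lemma 8.1, (8.3) and (8.6), $t|U|^2$ converges to a constant $A(\nu_0)$, uniformly on $I_t$. The uniformity shows that the time translation does not affect the limit. By (8.1), (8.7) and dominated convergence, $\|U\|^2\to\int A$. Finally,

$$
\big|2\mathcal H-\|U\|^2\big|\lesssim\int(|\eta|+\mathcal MU)(\mathcal MU)^2\,dx\lesssim t^{-1/4+\delta}.
$$

This completes the proof of Theorem 5.1. ∎

## Appendix. The modified energy

We prove Proposition 7.1. Replace $w$ by $\mathcal Gw$, so that the generator is (4.1). We discard terms bounded by $(\rho+t^{-2})\|w\|^2+\|f\|\|w\|$. These include all operators of order zero whose coefficients are $O((\mathcal MU)^2+\varepsilon/t)$. Below, $k$ is the frequency of $U$ in a first order symbol.

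We use diagonal corrections of order $-\frac12$ and off-diagonal corrections of order $-\frac32$. Their time derivatives have order zero. Indeed, a diagonal correction meets the first term of (4.1) only through a commutator, and its product with $\mathcal C$ is bounded.

**1. The diagonal terms at zero frequency.** Let $\mu^*=\mu(\nu,\xi)+\mu_1(h,\xi)$, with $\mu_1$ of order $-\frac12$ and $\mu_1(1,\xi)=0$. Put $E_0=\langle\operatorname{Op}(\mu^*)w,w\rangle$. By (2.4), the terms of size $1/t$ in $E_0'$ cancel at $h=1$. So $E_0'$ is given by a first order symbol of order zero.

Consider this symbol at $\nu=k=0$. By reversibility, the coefficient of $v$ in the diagonal part of $\mathcal K$ is imaginary. The real part of that diagonal symbol is therefore $\eta_xd(h,\xi)$. Since $\mathcal K$ has weight two, $d(h,0)=0$. With $\tilde\mu=\mu^*|_{\nu=0}$, the diagonal symbol of $E_0'$ at $\nu=k=0$ is $\eta_x$ times

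$$
\partial_\xi\Lambda_h\,\partial_h\tilde\mu-\partial_h\Lambda_h\,\partial_\xi\tilde\mu+2d\tilde\mu .
$$

The quotient $\partial_h\Lambda_h/\partial_\xi\Lambda_h$ is smooth and rapidly decaying. The quotient $d/\partial_\xi\Lambda_h$ is smooth of order $-\frac12$. So we can make this expression vanish by integrating along characteristics from $h=1$. This defines $\mu_1$.

**2. The off-diagonal terms at zero frequency.** The off-diagonal symbol may be taken even in $\xi$. At $\nu=k=0$ it vanishes for $\xi=0$, by weight. It is therefore divisible by $\Lambda_h$, and a first order off-diagonal correction $E_1$ of order $-\frac32$ removes it.

The symbol of $(E_0+E_1)'$ now vanishes at $\nu=k=0$ for every $h$. By Lemma 6.1(a), we may replace $\nu$ by $\iota\Lambda'(k)$ in the coefficient of $U^\iota$. The symbol is then divisible by $k$. By Lemma 6.1(b), we may set $h=1$. Thus

$$
(E_0+E_1)'=\operatorname{Re}\sum_{\iota\iota'\in\{++,\,+-,\,--\}}\iint k^2\varsigma^{\iota\iota'}(k,\xi)\,\widehat{\Phi^\iota}(k)\,\widehat{w^{\iota'}}(\xi)\,\overline{\hat w(k+\xi)}\,dk\,d\xi .
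$$

The symbols $\varsigma$ are smooth, of order zero in $\xi$, and of polynomial growth in $k$. The type $-+$ has been merged with $++$ by conjugation. The last two types are symmetrized under $\xi\mapsto-k-\xi$.

The operator $\mathcal G$ and the corrections change the cubic part of the energy by smooth symbols. So $k^2\varsigma$ differs from the corresponding symmetrization of $2\tilde a$ by a smooth multiple of $\Omega$. Hence $k^2\varsigma$ also satisfies (R1) and (R2).

**3. Division by the phases.** We subtract the cubic forms with symbols $k^2\varsigma/(i\Omega)$. Their derivatives along the free flow cancel the sum above. The nonlinear part of $U_t$ is $O(\rho)$ by Lemma 6.1(d). It remains to check the size of the quotients and the effect of $\Lambda_h-\Lambda$ in $w_t$.

*Type $++$.* By (2.2), $\Omega$ is $k\xi$ times a positive function. By (R1), $\varsigma$ vanishes at $\xi=0$. The quotient is a smooth diagonal symbol of order $-\frac12$ applied to $U$. The first order symbol of its commutator with $\operatorname{Op}(\Lambda_h)$ is divisible by $k$. So Lemma 6.1(b) again lets us set $h=1$.

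*Type $+-$.* Here $\Omega$ is $\xi(k+\xi)$ times a positive function, and $\varsigma$ vanishes on both lines. The quotient is a smooth off-diagonal symbol of order $-\frac32$ applied to $U_x$. Lemma 6.1(b) applies directly.

*Type $--$.* Away from the origin this is treated like the previous type. Near the origin, (R2) forces $\varsigma=O(k^2+\xi^2)$, because $k^2+k\xi+\xi^2$ is irreducible and prime to $k$. So the localized quotient $j=\varsigma/\Omega$ satisfies $|\partial^\alpha j|\lesssim(|k|+|\xi|)^{-|\alpha|}$.

Summing over dyadic annuli, $kj$ has an integrable kernel. The kernels of $\xi^2j$ and $(k+\xi)^2j$ also have a finite first moment. The first fact bounds the correction by $\varepsilon t^{-1/2}\|w\|^2$. It also handles all terms of $w_t$ of size $(\varepsilon t^{-1/2}+t^{-1})\|w\|$ in $H^{-2}$.

Up to such terms, $\operatorname{Op}(\Lambda_h-\Lambda)w=\partial_x^2(\eta w')$ with $\|w'\|\lesssim\|w\|$. This is handled by the first moment bound, because

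$$
|U_x(x)\,\eta(y)|\lesssim\varepsilon\rho\,\langle x-y\rangle .
$$

All corrections are $O(\varepsilon\|w\|^2)$, and the proposition follows. ∎
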